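\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem{intcor}[intthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{notn}[lem]{Definition/Notation}
\newtheorem{disc}[lem]{Remark}
\newtheorem{constr}[lem]{Construction}
\newtheorem{ex}[lem]{Example}
\newtheorem{question}[lem]{Question}
\newtheorem{para}[lem]{}

\newcommand{\D}{\mathcal{D}}
\newcommand{\Dp}{\mathcal{D}^{\mathrm f}_{+}}
\newcommand{\cata}{\mathcal{A}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\fd}{\operatorname{fd}}
\newcommand{\gdim}{\operatorname{G-dim}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\codepth}{\operatorname{codepth}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\rank}{\operatorname{rank}}
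\newcommand{\ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rhom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\coker}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\shift}{\mathsf{\Sigma}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\comp}[1]{\widehat{#1}}
\newcommand{\xra}{\xrightarrow}
\newcommand{\vf}{\varphi}
\newcommand{\tac}{\textup{(tac)}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Composition and Gorenstein dimension]{Sharp codepth bounds for composing homomorphisms of finite Gorenstein dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Auslander classes, embedding codepth, Gorenstein dimension, Hilbert--Burch theorem, local homomorphisms, totally acyclic complexes}
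\subjclass[2020]{13B10, 13D02, 13D05, 13D09}

\begin{abstract}
Let $\vf\colon R\to S$ and $\psi\colon S\to T$ be local ring homomorphisms of finite Gorenstein dimension. Sather-Wagstaff proved that $\psi\circ\vf$ has finite Gorenstein dimension when $\psi$ has finite complete intersection dimension.

We remove the extra hypothesis on $\psi$ when $R$ has embedding codepth at most $3$. If $\vf$ has finite flat dimension, we also remove it when $\codepth(S)\leq\codepth(R)+2$ or $\codepth(S)\leq 6$. All three bounds are optimal: over any field, and for any $c\geq 4$ and $d\geq c+3$, the conclusion fails for a finite free map $\vf$ from a ring of codepth $c$ to a ring of codepth $d$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\vf\colon R\to S$ and $\psi\colon S\to T$ be local homomorphisms of commutative noetherian local rings. Building on the Gorenstein dimension of Auslander and Bridger~\cite{AB}, Avramov and Foxby~\cite{AF} introduced homomorphisms of finite Gorenstein dimension, and they asked whether $\psi\circ\vf$ is such a homomorphism whenever $\vf$ and $\psi$ are. They showed that it is when $\psi$ has finite flat dimension. Sather-Wagstaff~\cite[(6.2)]{SW} weakened that assumption to the finiteness of the complete intersection dimension of $\psi$. The survey~\cite[\S7]{CFH} discusses the problem.

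Less has been published for an arbitrary $\psi$ of finite Gorenstein dimension. The answer is positive when $R$ is Gorenstein or $\vf$ is quasi-Gorenstein~\cite{AF}. A theorem of Nasseh and Sather-Wagstaff~\cite{NS} implies that it is also positive when the \emph{embedding codepth}
$$\codepth(S):=\edim(S)-\depth(S)$$
is at most $3$; see Remark~\ref{general}. In all three cases, the semidualizing complex attached to $\vf$ is either free or dualizing.

Our first result removes the complete intersection hypothesis from Sather-Wagstaff's theorem in ranges where that complex need not be free or dualizing. The cost is a numerical condition on the first map. The proof is in~\ref{proofA}, and Theorem~\ref{compose} gives a version for complexes.

\begin{intthm}\label{thmA}
Let $\vf\colon R\to S$ and $\psi\colon S\to T$ be local ring homomorphisms of finite Gorenstein dimension. Then $\psi\circ\vf$ has finite Gorenstein dimension in each of the following cases.
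\begin{enumerate}[\quad\rm(a)]
\item $\codepth(R)\leq 3$, or $R$ is Cohen--Macaulay of multiplicity at most $7$.
\item $\vf$ has finite flat dimension and $\codepth(S)\leq\codepth(R)+2$.
\item $\vf$ has finite flat dimension and $\codepth(S)\leq 6$.
\item $\vf$ is flat and $S$ is artinian of length at most $31$.
\end{enumerate}
\end{intthm}

None of the numbers $3$, $7$, $2$, $6$, $31$ can be increased. One pair of homomorphisms shows this for all five, namely the case $(c,d)=(4,7)$ of the next result, which is proved in~\ref{proofB}.

\begin{intthm}\label{thmB}
Let $k$ be a field, and fix integers $c\geq 4$ and $d\geq c+3$. There are local homomorphisms $\vf\colon R\to S$ and $\psi\colon S\to T$ of finite-dimensional $k$-algebras with $\codepth(R)=c$ and $\codepth(S)=d$ such that $S$ is free over $R$, the map $\psi$ has finite Gorenstein dimension, and $\psi\circ\vf$ has infinite Gorenstein dimension. For $(c,d)=(4,7)$ one can take $R$ of length $8$ and $S$ of length $32$.
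\end{intthm}

Call $\vf$ \emph{composable} if $\psi\circ\vf$ has finite Gorenstein dimension for every local homomorphism $\psi\colon S\to T$ of finite Gorenstein dimension. The two theorems immediately give the following classification.

\begin{intcor}
Fix integers $c,d\geq 0$.
\begin{enumerate}[\quad\rm(a)]
\item All local homomorphisms of finite Gorenstein dimension with source of codepth $c$ are composable if and only if $c\leq 3$.
\item All local homomorphisms of finite flat dimension with source of codepth $c$ and target of codepth $d$ are composable if and only if $c\leq 3$ or $d\leq c+2$.
\end{enumerate}
\end{intcor}

Finite flat dimension cannot be omitted from Theorem~\ref{thmA}(b). We have not been able to decide whether it can be omitted from Theorem~\ref{thmA}(c); see Remark~\ref{general} and Question~\ref{open}.

The proof of Theorem~\ref{thmA} rests on the following result, proved in~\ref{proofD}.

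\begin{intthm}\label{thmD}
Let $R$ be a local ring that has codepth at most $3$, or is Cohen--Macaulay of multiplicity at most $7$. Then every acyclic complex of finitely generated free $R$-modules is totally acyclic.
\end{intthm}

To prove it we pass to the Koszul homology algebra and use its classification by Weyman~\cite{We} and by Avramov, Kustin and Miller~\cite{AKM}. This strategy comes from~\cite{Av12,AINS,NS}. The statement on multiplicity also uses a theorem of Christensen and Veliche~\cite{CV}.

In Theorem~\ref{thmA}(b) the ring $R$ is arbitrary, so Theorem~\ref{thmD} does not apply to it. We use the Hilbert--Burch theorem to replace $R$ by a ring of codepth at most $2$ that gives rise to the same two semidualizing complexes, in the opposite order.

The examples behind Theorem~\ref{thmB} are guided by earlier acyclic complexes that are not totally acyclic. Jorgensen and \c{S}ega~\cite{JS} found a nonperiodic one in embedding dimension $4$, and Hughes, Jorgensen and \c{S}ega~\cite[(2.4)]{HJS} found a periodic one in embedding dimension $5$. Our examples are verified directly.

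\section{Gorenstein Dimension and Change of Rings}

Local rings are commutative and noetherian. The maximal ideal of $R$ is $\m$.

\begin{notn}\label{basics}
Complexes are graded homologically, and $\D(R)$ is the derived category of $R$. We write $\simeq$ for an isomorphism in $\D(R)$ and $\sim$ for one up to shift. The subcategory $\Dp(R)$ consists of the complexes $Y$ with every $\HH_i(Y)$ finitely generated and $\HH_i(Y)=0$ for $i\ll0$. Such a complex is \emph{homologically finite} if also $\HH_i(Y)=0$ for $i\gg0$.

For a homologically finite complex $M$, the condition $\gdim_R(M)<\infty$ means that $\rhom_R(M,R)$ is homologically bounded and that the biduality morphism $M\to\rhom_R(\rhom_R(M,R),R)$ is an isomorphism. In that case $\rhom_R(M,R)$ has finite G-dimension as well.

An acyclic complex $X$ of finitely generated free modules is \emph{totally acyclic} if $\Hom_R(X,R)$ is acyclic. The cokernels of the differentials of such complexes are the \emph{totally reflexive} modules. Bounded complexes of totally reflexive modules have finite G-dimension. A module $M$ of finite G-dimension has $\ext^i_R(M,R)=0$ for $i>\depth(R)$. See~\cite{AB,CFH}.
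\end{notn}

\begin{notn}\label{auslander}
A homologically finite $R$-complex $C$ is \emph{semidualizing} when homothety gives $R\simeq\rhom_R(C,C)$. Its \emph{Auslander class} $\cata_C(R)$ consists of the homologically bounded complexes $M$ for which $C\lotimes_RM$ is homologically bounded and the unit
$$\gamma^C_M\colon M\to\rhom_R(C,C\lotimes_RM)$$
is an isomorphism. This class does not change when $C$ is shifted.

A complete local ring $R$ has a dualizing complex $D^R$, unique up to shift. By~\cite[(4.7)]{Ch}, a homologically finite $R$-complex lies in $\cata_{D^R}(R)$ exactly when it has finite G-dimension.
\end{notn}

\begin{disc}\label{surj}
Let $Q\to S$ be a surjection of complete local rings with $\gdim_Q(S)$ finite, and set
$$C=S\lotimes_QD^Q\qquad\text{and}\qquad B=\rhom_Q(S,Q).$$
By~\cite[(5.1),(5.3)]{Ch} and~\ref{auslander}, the $S$-complex $C$ is semidualizing, and each homologically finite $S$-complex $M$ satisfies
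\begin{equation}\label{restrict}
\gdim_Q(M)<\infty\iff M\in\cata_C(S).
\end{equation}
Take $D^S=\rhom_Q(S,D^Q)$. Adjointness gives $\rhom_S(C,D^S)\simeq B$. Hence $B$ is semidualizing by~\cite[(2.12)]{Ch}. Since $D^S$ has finite injective dimension, \cite[(4.4)]{Ch} shows that evaluation is an isomorphism
\begin{equation}\label{product}
C\lotimes_SB\simeq D^S.
\end{equation}
\end{disc}

\begin{disc}\label{qgor}
Let $Q\to S$ be a surjection of local rings with $\rhom_Q(S,Q)\sim S$, such as the quotient by a regular element. Then $\rhom_Q(Y,Q)\sim\rhom_S(Y,S)$ for all $S$-complexes $Y$. Moreover, a homologically finite $S$-complex has finite G-dimension over $Q$ if and only if it has finite G-dimension over $S$; see~\cite[(6.5)]{Ch}.
\end{disc}

\begin{notn}\label{cohen}
Every local homomorphism $\vf\colon R\to S$ has a \emph{Cohen factorization} $R\to R'\to\comp S$ by~\cite[(1.1)]{AFH}. Here $R'$ is complete, the first map is flat with regular closed fibre, and the second is surjective. One has $\fd(\vf)<\infty$ if and only if $\pd_{R'}(\comp S)<\infty$; see~\cite[\S3]{AFH}.

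For a homologically finite $S$-complex $M$, the condition $\gdim_\vf(M)<\infty$ means $\gdim_{R'}(\comp S\lotimes_SM)<\infty$. It is independent of the factorization~\cite[(3.2)]{IS}. When it holds for $M=S$, the map $\vf$ has \emph{finite Gorenstein dimension}. If $R$ is complete and $\vf$ is module-finite, this is equivalent to $\gdim_R(S)<\infty$, by~\cite[(3.6)]{IS} and~\ref{auslander}.

Let $\mathbf t\subset R'$ lift a regular system of parameters of $R'/\m R'$. Then $\mathbf t$ is an $R'$-regular sequence and is part of a minimal generating set of the maximal ideal. The ring $R'/(\mathbf t)$ is flat over $R$, and its maximal ideal is generated by $\m$. It therefore has the same depth and Hilbert function as $R$. In particular, $\codepth(R')=\codepth(R)$.
\end{notn}

\section{Acyclic Complexes in Small Codepth}

This section contains the proof of Theorem~\ref{thmD}. We use the terminology of~\cite{Ly}.

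\begin{defn}
A local ring \emph{satisfies} \tac\ if each acyclic complex of finitely generated free modules over it is totally acyclic.
\end{defn}

\begin{lem}\label{tac01}
For a local ring $R$, the following conditions are equivalent.
\begin{enumerate}[\quad\rm(i)]
\item $R$ satisfies \tac.
\item If $Y\in\Dp(R)$ and $\rhom_R(Y,R)$ is homologically bounded, then $Y$ is homologically finite and $\gdim_R(Y)<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(i)$\implies$(ii). Choose a complex $F\simeq Y$ of finitely generated free modules with $F_i=0$ for $i\ll0$, and choose $n$ such that $F^*=\Hom_R(F,R)$ is exact in degrees $\leq-n$. Splice the truncation $(F^*)_{\leq -n}$ with a degreewise finite free resolution of $\Ker(\partial^{F^*}_{-n})$. The resulting complex is acyclic, hence totally acyclic. Its dual is totally acyclic and agrees with $F$ in degrees $\geq n$. Thus $\HH_i(F)=0$ for $i>n$, and $\coker(\partial^F_{n+1})$ is totally reflexive. It follows that $Y$ is isomorphic to a bounded complex of totally reflexive modules.

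(ii)$\implies$(i). Let $X$ be an acyclic complex of finitely generated free modules, and set $Z_n=\Ker(\partial^X_n)$. The complex $Y=\Hom_R(X_{\leq n},R)$ is in $\Dp(R)$, and
$$\rhom_R(Y,R)\simeq X_{\leq n}\simeq\shift^nZ_n.$$
By (ii), the complex $Y$ has finite G-dimension, and hence so does $Z_n$. With $t=\depth(R)$ we obtain $\ext^1_R(Z_{n+t},R)\cong\ext^{t+1}_R(Z_n,R)=0$ for all $n$. Therefore $\Hom_R(X,R)$ is acyclic.
\end{proof}

\begin{lem}\label{tac02}
Let $R$ be a local ring.
\begin{enumerate}[\quad\rm(a)]
\item If $R\to R'$ is flat and local and $R'$ satisfies \tac, then so does $R$.
\item If $x\in\m$ is $R$-regular, then $R$ satisfies \tac\ if and only if $R/(x)$ does.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from faithful flatness. In (b), the forward implication follows from Lemma~\ref{tac01} and Remark~\ref{qgor}. For the converse, let $X$ be an acyclic complex of finitely generated free $R$-modules, with dual $X^*$. Then $X/xX$ is acyclic, so its dual $X^*/xX^*$ is acyclic. Thus $\HH_i(X^*)=x\HH_i(X^*)$ for each $i$, and Nakayama's lemma applies.
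\end{proof}

The next lemma will be applied both to artinian rings and to Koszul homology algebras. Graded rings are viewed as DG algebras with zero differential.

\begin{lem}\label{socle}
Let $A=\bigoplus_{i\geq0}A_i$ be a graded-commutative ring of finite length over the artinian local ring $A_0$, and let $\fa$ be its homogeneous maximal ideal. Assume that $\fa=Aw\oplus J$, where $w\neq0$ is homogeneous, $\fa w=0$, and $J\neq0$ is a homogeneous ideal.

Let $N$ be a DG $A$-module with $\partial(N)\subseteq\fa N$ whose underlying graded module is free, with finitely many basis elements in each degree. If $\HH_i(N)=0$ for $i\ll0$, then $N_i=0$ for $i\ll0$.
\end{lem}

\begin{proof}
Set $U=N/\fa N$ and $s=|w|+1$. As $N$ is free, we have $\fa N=wN\oplus JN$, and multiplication by $w$ identifies $U$ with $wN$. Also, $\partial(\fa N)\subseteq\fa^2N\subseteq JN$. Hence there is an $A/\fa$-linear map $\theta\colon U\to U$ of degree $-s$ such that
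$$\partial(n)\equiv w\,\theta(\overline n)\pmod{JN}\qquad\text{for all $n\in N$.}$$

Fix $m$ with $\HH_i(N)=0$ for $i<m$. Let $i\leq m$ and $u\in U_{i-s}$. The element $wu\in N_{i-1}$ is a cycle, since $w\fa=0$. Thus
\begin{equation}\label{lift}
wu=\partial(n)\quad\text{for some $n\in N_i$, and then $\theta(\overline n)=u$.}
\end{equation}
So $\theta\colon U_i\to U_{i-s}$ is surjective for all $i\leq m$. These vector spaces are finite-dimensional. After decreasing $m$, we may therefore assume that $\theta\colon U_i\to U_{i-s}$ is bijective for all $i\leq m$.

Now~\eqref{lift} shows that, for $i\leq m$, every element of $U_i$ has a representative $n$ with $\partial(n)\in wN$. Because $\fa$ is nilpotent and $A$ is nonnegatively graded, the submodule generated by these representatives contains $N_i$ for all $i\leq m$. Consequently $\partial(N_i)\subseteq wN$ for $i\leq m$.

Let $n\in N$ and $a\in J$ be homogeneous with $|a|+|n|<m$. Then $\partial(an)=\pm a\partial(n)=0$, so $an$ is the boundary of an element of degree at most $m$. Hence $an\in wN\cap JN=0$. Since $J\neq0$, the free module $N$ has no basis elements in sufficiently low degrees.
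\end{proof}

\begin{disc}\label{class}
Let $(R,\m,k)$ be a complete local ring of codepth $c\leq3$ that is not Gorenstein, so $c\geq2$. Let $K$ be the Koszul complex on a minimal generating set of $\m$, and set $A=\HH(K)$. We need the following facts from Avramov~\cite{Av12}.
\begin{enumerate}[\quad\rm(a)]
\item One has $A_i\neq0$ for $0\leq i\leq c$, and $\sum_i(-1)^i\rank_kA_i=0$. The DG algebras $K$ and $A$ are linked by quasiisomorphisms of DG algebras compatible with the augmentations to $k$. See~\cite[(1.2),(1.7)]{Av12}.
\item There is a decomposition $A=A'\ltimes W$ with $A'_{\geq1}W=0$, where the ranks of $A'_0,\dots,A'_3$ are given by one of the following columns. Class $\mathbf S$ occurs for $c=2$, and the others for $c=3$. See~\cite[(1.3)]{Av12}, which records the results of~\cite{AKM,We}.
$$\begin{array}{c|c|c|c|c}
\mathbf S&\mathbf T&\mathbf B&\mathbf G(r)&\mathbf H(p,q)\\ \hline
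1,0,0,0&1,3,3,0&1,2,3,1&1,r,r,1&1,\,p+1,\,p+q,\,q
\end{array}$$
\item In class $\mathbf G(r)$, the condition $W=0$ would make $R$ Gorenstein~\cite[(1.4.2)]{Av12}. In class $\mathbf H(p,q)$, it implies $R\cong Q/(z)$, where $Q$ is a local ring of codepth $2$ and $z$ is $Q$-regular. This is the implication (ii)$\implies$(iv) of~\cite[(3.3)]{Av12}.
\end{enumerate}
By (a), one has $W\neq0$ in classes $\mathbf S$, $\mathbf T$ and $\mathbf B$. Thus either $W\neq0$, or $c=3$ and $R$ is the quotient of a ring of codepth $2$ by a regular element.
\end{disc}

\begin{para}\label{proofD}
\emph{Proof of Theorem~\ref{thmD}.}
Gorenstein rings satisfy \tac, as they have finite self-injective dimension. So we assume that $R$ is not Gorenstein.

\textbf{Step 1.} Assume $\codepth(R)\leq3$. By Lemma~\ref{tac02}(a) we may take $R$ complete, and we use the notation of Remark~\ref{class}. That remark and Lemma~\ref{tac02} reduce us to the case $W\neq0$. Write $W=kw\oplus W'$ as graded vector spaces, with $w\neq 0$, and set $J=A'_{\geq1}\oplus W'$. Since $\rank_kA\geq3$, we have $J\neq0$. Thus $A$ satisfies the hypotheses of Lemma~\ref{socle}.

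Let $Y\in\Dp(R)$ be such that $\rhom_R(Y,R)$ is homologically bounded. The quasiisomorphisms in Remark~\ref{class}(a) induce an equivalence $\D(K)\to\D(A)$ that preserves homology and takes $K$ to $A$ and $k$ to $k$. Let $Z$ be the image of $K\otimes_RY$. Its homology is degreewise finite-dimensional and vanishes in low degrees. Hence $Z$ has a minimal semifree resolution $L$ with finitely many basis elements in each degree and none in low degrees.

As $A$ is finite-dimensional, the DG module $N=\Hom_A(L,A)$ is free as a graded module on the dual basis, and $\partial(N)\subseteq A_{\geq1}N$. Its homology
$$\HH(N)\cong\HH(\rhom_K(K\otimes_RY,K))\cong\HH(K\otimes_R\rhom_R(Y,R))$$
is bounded. Lemma~\ref{socle} now shows that the basis of $L$ is finite. Therefore
$$\ext_R(Y,k)\cong\ext_K(K\otimes_RY,k)\cong\ext_A(Z,k)$$
is bounded. So the minimal free resolution of $Y$ is bounded, and $R$ satisfies condition (ii) of Lemma~\ref{tac01}.

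\textbf{Step 2.} Assume that $R$ is Cohen--Macaulay of multiplicity at most $7$. Lemma~\ref{tac02} allows us to make the residue field infinite and then factor out a minimal reduction of $\m$. Thus we may assume that $R$ is artinian of length at most $7$. By Step 1 we may also assume $\edim(R)\geq4$.

A complex of finitely generated free modules is the direct sum of a contractible complex and a complex $X$ with $\partial(X)\subseteq\m X$. It suffices to show that such an $X$ is zero if it is acyclic.

Suppose that the socle of $R$ contains an element $w\notin\m^2$. Extending $w$ to a minimal generating set of $\m$ gives $\m=Rw\oplus J$ with $J\neq0$. Lemma~\ref{socle} yields $X_i=0$ for $i\ll0$, and then $X=0$ by Nakayama's lemma.

Otherwise the socle lies in $\m^2$, which has length at most $2$. Since $R$ is not Gorenstein, the socle equals $\m^2$ and has length $2$. Hence $\m^3=0\neq\m^2$, and $R$ has length $7$. By~\cite[Theorem A]{CV}, a non-Gorenstein ring with $\m^3=0\neq\m^2$ that has a nonzero acyclic complex of this kind has length $2\edim(R)$. As $7$ is odd, we conclude $X=0$.\qed
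\end{para}

\section{Auslander Classes and Composition}

A surjection $Q\to S$ of finite G-dimension determines two semidualizing $S$-complexes. We first show that \tac\ for $Q$ controls the Auslander classes of both.

\begin{prop}\label{both}
Let $Q\to S$ be a surjection of complete local rings such that $\gdim_Q(S)<\infty$ and $Q$ satisfies \tac. Set $C=S\lotimes_QD^Q$ and $B=\rhom_Q(S,Q)$. Let $M$ be a homologically finite $S$-complex with $\gdim_S(M)<\infty$.
\begin{enumerate}[\quad\rm(a)]
\item One has $\gdim_Q(M)<\infty$, that is, $M\in\cata_C(S)$.
\item One has $M\in\cata_B(S)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be any homologically finite $S$-complex of finite G-dimension. The complex $B\lotimes_SN$ belongs to $\Dp(Q)$. Adjointness and the semidualizing property of $B$ give
$$\rhom_Q(B\lotimes_SN,Q)\simeq\rhom_S(N,\rhom_S(B,B))\simeq\rhom_S(N,S),$$
and the last complex is homologically bounded. By Lemma~\ref{tac01}, the complex $B\lotimes_SN$ is homologically finite and has finite G-dimension over $Q$. The same is then true of its $Q$-dual $\rhom_S(N,S)$.

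(a) Take $N=\rhom_S(M,S)$, so that $\rhom_S(N,S)\simeq M$, and use~\eqref{restrict}.

(b) Take $N=M$. By~\eqref{restrict}, the complex $Y=B\lotimes_SM$ is in $\cata_C(S)$; in particular, it is homologically bounded. Under adjointness, the composition
$$M\xra{\gamma^B_M}\rhom_S(B,Y)\xra{\rhom_S(B,\gamma^C_Y)}\rhom_S(B,\rhom_S(C,C\lotimes_SY))$$
is the unit for the complex $C\lotimes_SB$. That complex is dualizing by~\eqref{product}, so the composition is an isomorphism by~\ref{auslander}. The second arrow is an isomorphism because $Y\in\cata_C(S)$. Hence $\gamma^B_M$ is an isomorphism.
\end{proof}

The next lemma exchanges the roles of $B$ and $C$. It uses the classical observation that Hilbert--Burch resolutions are specializations of generic ones.

\begin{lem}\label{swap}
Let $R\to S$ be a surjection of complete local rings with $\pd_R(S)\leq2$. There is a surjection of complete local rings $Q\to S$ such that $\codepth(Q)\leq2$, $\pd_Q(S)<\infty$, and
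$$\rhom_Q(S,Q)\sim S\lotimes_RD^R\qquad\text{in $\D(S)$.}$$
\end{lem}

\begin{proof}
We first construct a surjection $P\to R$, with $P$ complete and regular, and a quotient $Q$ of $P$ with a $P$-free resolution $F$ of length at most $2$ such that $R\otimes_PF$ resolves $S$. Start with a surjection $P_0\to R$ from a complete regular local ring.

If $\pd_R(S)=0$, take $Q=P=P_0$. If $\pd_R(S)=1$, then $S=R/(a)$ with $a$ regular; take $P=P_0[\![z]\!]$ with $z\mapsto a$, and $Q=P/(z)$.

Assume $\pd_R(S)=2$. By the Hilbert--Burch theorem~\cite[(20.15)]{Ei}, the minimal resolution of $S$ has the form
$$0\to R^n\xra{(r_{ij})}R^{n+1}\xra{a\delta}R\to0,$$
where $a$ is a nonzerodivisor and $\delta$ is the row of signed maximal minors of $(r_{ij})$. If $a\in\m$, take $P=P_0[\![z,x_{ij}]\!]$ with $z\mapsto a$ and $x_{ij}\mapsto r_{ij}$. If $a$ is a unit, rescale to get $a=1$, omit the variable $z$, and put $z=1$. Let $\Delta$ be the row of signed maximal minors of $(x_{ij})$. These minors generate an ideal of grade $2$, so the complex
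$$F=\quad 0\to P^n\xra{(x_{ij})}P^{n+1}\xra{z\Delta}P\to0$$
is a resolution of $Q=P/(z\Delta)$. It has the required property.

In each case we have $Q\lotimes_PR\simeq S$. This implies $\pd_Q(S)\leq\pd_P(R)<\infty$. The Auslander--Buchsbaum formula gives $\codepth(Q)\leq\pd_P(Q)\leq2$.

The last assertion is Tor-independent base change; see~\cite[(4.4.1)]{Li}. Explicitly, take $D^R=\rhom_P(R,P)$. Since $Q\lotimes_PR\simeq S$, the natural morphism $Q\lotimes_PD^R\to S\lotimes_RD^R$ is an isomorphism in $\D(Q)$. Evaluation $D^R\to P$ therefore induces a morphism $S\lotimes_RD^R\to Q$ in $\D(Q)$. Its adjoint is a morphism $S\lotimes_RD^R\to\rhom_Q(S,Q)$ in $\D(S)$. Viewed over $Q$, this is the natural morphism
$$Q\lotimes_P\rhom_P(R,P)\to\rhom_Q(Q\lotimes_PR,Q),$$
which is an isomorphism because $\pd_P(R)$ is finite.
\end{proof}

\begin{thm}\label{compose}
Let $\vf\colon R\to S$ be a local homomorphism of finite Gorenstein dimension that satisfies condition \textup{(a)} or \textup{(b)} of Theorem~\ref{thmA}. Let $\psi\colon S\to T$ be a local homomorphism and $M$ a homologically finite $T$-complex. If $\gdim_\psi(M)$ is finite, then so is $\gdim_{\psi\circ\vf}(M)$.
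\end{thm}

\begin{proof}
\textbf{Step 1.} We reduce to surjections. Choose a Cohen factorization $S\to S'\to\comp T$ of $\psi$, and set $M'=\comp T\lotimes_TM$. Then $\gdim_{S'}(M')<\infty$. As $S\to S'$ is flat, the composition $R\to S'$ has finite Gorenstein dimension by~\cite[(4.7)]{AF} or~\cite[(6.2)]{SW}, and it has finite flat dimension if $\vf$ does.

Choose a Cohen factorization $R\to R'\to S'$ of this composition. Then $\gdim_{R'}(S')$ is finite, and $\pd_{R'}(S')$ is finite when $\fd(\vf)$ is. By~\ref{cohen}, we have
$$\codepth(R')=\codepth(R)\qquad\text{and}\qquad\codepth(S')=\codepth(S).$$
Since $R\to R'\to\comp T$ is a Cohen factorization of $\psi\circ\vf$, it remains to show $\gdim_{R'}(M')<\infty$.

\textbf{Step 2.} Assume (a). With $\mathbf t$ as in~\ref{cohen}, the ring $R'/(\mathbf t)$ also satisfies (a). So $R'$ satisfies \tac\ by Theorem~\ref{thmD} and Lemma~\ref{tac02}(b). Now apply Proposition~\ref{both}(a) to $R'\to S'$.

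\textbf{Step 3.} Assume (b). Let $I$ be the kernel of $R'\to S'$, and let $\m'$ be the maximal ideal of $R'$. We first arrange that $I\subseteq(\m')^2$.

If this fails, then $I$ is a nonzero ideal of finite projective dimension, so it contains a regular element. Prime avoidance provides a regular element $x\in I\smallsetminus(\m')^2$. The ring $R'/(x)$ has the same codepth as $R'$, and $\pd_{R'/(x)}(S')$ is finite by Nagata's theorem~\cite[(2.2.3)]{Av98}. By Remark~\ref{qgor} we may replace $R'$ with $R'/(x)$. This lowers the embedding dimension, so after finitely many steps we have $I\subseteq(\m')^2$.

Now $R'$ and $S'$ have equal embedding dimensions, and hence
$$\pd_{R'}(S')=\depth(R')-\depth(S')=\codepth(S)-\codepth(R)\leq2.$$
Let $Q\to S'$ be the surjection given by Lemma~\ref{swap}. The ring $Q$ satisfies \tac\ by Theorem~\ref{thmD}, so Proposition~\ref{both}(b) yields
$$M'\in\cata_{\rhom_Q(S',Q)}(S')=\cata_{S'\lotimes_{R'}D^{R'}}(S').$$
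Applying~\eqref{restrict} to $R'\to S'$, we conclude that $\gdim_{R'}(M')$ is finite.
\end{proof}

\begin{para}\label{proofA}
\emph{Proof of Theorem~\ref{thmA}.}
For (a) and (b), take $M=T$ in Theorem~\ref{compose}.

In case (c), either $\codepth(R)\leq3$ and (a) applies, or $\codepth(S)\leq6\leq\codepth(R)+2$ and (b) applies.

In case (d), flatness implies that $R$ is artinian and that the lengths satisfy $\ell(S)=\ell(R)\,\ell(S/\m S)$. If $\ell(R)\leq7$, then (a) applies. Otherwise $\ell(S/\m S)\leq3$, so
$$\edim(S)\leq\edim(R)+\edim(S/\m S)\leq\edim(R)+2,$$
and (b) applies.\qed
\end{para}

\section{Optimality of the Bounds}

Fix a field $k$ and set $\Lambda=k[x]/(x^2)$. Unadorned tensor products are over $k$, and $(-)^\vee=\Hom_k(-,k)$. An endomorphism $\partial$ is called \emph{exact} if its kernel equals its image.

\begin{disc}\label{count}
Let $\Theta$ and $\Theta'$ be endomorphisms of a finite-dimensional $k$-vector space $Z$. The complex
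$$\Lambda\otimes Z\xra{x\otimes\Theta}\Lambda\otimes Z\xra{x\otimes\Theta'}\Lambda\otimes Z$$
has middle homology of dimension $2\rank_kZ-\rank\Theta-\rank\Theta'$. Thus it is exact if and only if $\Theta$ and $\Theta'$ are bijective.
\end{disc}

\begin{constr}\label{ring}
With indices in $\mathbb Z/3$, set
$$R=\Lambda[a_1,a_2,a_3]/(a_ia_{i+1},\ a_i^2-xa_{i+1}\mid i\in\mathbb Z/3).$$
This is a standard graded $k$-algebra defined by seven linearly independent quadrics in four variables. The elements $xa_i$ form a basis of $R_2$, and $R_3=xR_2=0$. Hence $R$ is free over $\Lambda$ on $1,a_1,a_2,a_3$. It has length $8$ and codepth $4$.

Let $E$ be the free $R$-module on $e_1,e_2,e_3$. Define $R$-linear endomorphisms
$$\alpha(e_i)=a_ie_{i+1}\qquad\text{and}\qquad\alpha'(e_{i+1})=a_ie_i.$$
They are transposes of one another, and both have square zero. The twelve elements $e_i$, $a_ie_i$, $a_ie_{i+1}$, $a_{i+1}e_i$ form a $\Lambda$-basis of $E$, on which these maps act as follows:
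$$\begin{array}{llll}
\alpha\colon& e_i\mapsto a_ie_{i+1}\mapsto0,\quad& a_ie_i\mapsto x\cdot a_{i+1}e_{i+1},\quad& a_{i+1}e_i\mapsto0;\\[2pt]
\alpha'\colon& e_{i+1}\mapsto a_ie_i\mapsto0,& a_ie_{i+1}\mapsto x\cdot a_{i+1}e_i,& a_{i+1}e_i\mapsto0.
\end{array}$$
For $u\in\{\alpha,\alpha'\}$, let $E_u$ be the $\Lambda$-span of the six elements $e_i$ and $u(e_i)$, and let $H_u$ be the $k$-span of the other six basis elements. The table shows that
\begin{equation}\label{split}
E=E_u\oplus(\Lambda\otimes H_u)
\end{equation}
is a decomposition into $u$-stable $\Lambda$-modules with the following properties.
\begin{enumerate}[\quad\rm(a)]
\item On $E_u$ one has $uh_u+h_uu=1$, where $h_u$ is the $\Lambda$-linear map with $u(e_i)\mapsto e_i\mapsto0$.
\item On $\Lambda\otimes H_u$ one has $u=x\otimes\beta_u$ for an endomorphism $\beta_u$ of $H_u$.
\item One has $\beta_{\alpha'}^2=0$ and $\beta_\alpha=\sigma\oplus0$. Here $\sigma$ cyclically permutes the basis $a_1e_1,a_2e_2,a_3e_3$ of a subspace $H\subseteq H_\alpha$.
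\end{enumerate}
\end{constr}

The examples come from the contrast in (c): transposition turns an operator with a fixed vector into a nilpotent one.

\begin{constr}\label{module}
Choose a finite field extension $k'$ of $k$ with at least seven elements. There is an element $\lambda\in k'$ such that
$$\lambda^3\neq1\qquad\text{and}\qquad(1-\lambda)^3\neq1.$$
In particular, $\lambda\neq0,1$. Let $V$ be a nonzero finite-dimensional $k'$-vector space with pairwise anticommuting $k'$-linear endomorphisms $g_0,g_1,g_2$ such that
$$g_0^2=-1,\qquad g_1^2=\lambda,\qquad g_2^2=1-\lambda.$$
In any characteristic, one can take the Clifford algebra of the diagonal quadratic form with coefficients $-1,\lambda,1-\lambda$. The space $V^\vee$ with the transposed maps has the same properties, and we denote those maps by $g_i$ as well.

Set $S=R\otimes_\Lambda R$, and define $\vf\colon R\to S$ by $\vf(r)=1\otimes r$. The local ring $S$ is free of rank $4$ over $R$. It has length $32$ and codepth $7$.

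For $u,v\in\{\alpha,\alpha'\}$, let $X(u,v,V)$ be the finitely generated free $S$-module $(E\otimes_\Lambda E)\otimes V$ equipped with the $S$-linear endomorphism
$$\partial=x\otimes g_0+(u\otimes1)\otimes g_1+(1\otimes v)\otimes g_2.$$
The maps $x$, $u\otimes1$ and $1\otimes v$ commute and have square zero, while the $g_i$ anticommute. Hence $\partial^2=0$. Let $M$ be the cokernel of $\partial$ on $X(\alpha,\alpha',V)$.
\end{constr}

\begin{prop}\label{example}
The $S$-module $M$ is totally reflexive, and $\ext^i_R(M,R)\neq0$ for all $i\geq1$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We show that $\partial$ is exact on $X(u,v,V)$ when $u\neq v$. By~\eqref{split}, this module is the direct sum of the $\partial$-stable $\Lambda$-modules
$$(E_u\otimes_\Lambda E)\otimes V,\qquad H_u\otimes E_v\otimes V,\qquad\Lambda\otimes H_u\otimes H_v\otimes V.$$
On the first summand set $h=h_u\otimes1\otimes g_1^{-1}$. Since $g_1^{-1}$ anticommutes with $g_0$ and $g_2$, we get $\partial h+h\partial=1$ from~\ref{ring}(a). On the second summand the same identity holds with $h=1\otimes h_v\otimes g_2^{-1}$. So $\partial$ is exact on these two.

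On the third summand, $\partial=x\otimes\Theta$ with $\Theta=g_0+\beta_ug_1+\beta_vg_2$, where each operator acts on its own tensor factor. The relations among the $g_i$ give
$$\Theta^2=-1+\lambda\beta_u^2+(1-\lambda)\beta_v^2.$$
Since $u\neq v$ and $\beta_{\alpha'}^2=0$, this equals $-1+\mu\beta_\alpha^2$ with $\mu\in\{\lambda,1-\lambda\}$. Every nonzero eigenvalue of $\beta_\alpha^2$ is a cube root of unity, and $\mu^3\neq1$. Therefore $\Theta$ is bijective, and Remark~\ref{count} applies.

\textbf{Step 2.} Set $X=X(\alpha,\alpha',V)$. Transposing matrices identifies $\Hom_S(X,S)$ with $X(\alpha',\alpha,V^\vee)$. By Step 1, applied to $V$ and $V^\vee$, the complex
$$\cdots\xra{\partial}X\xra{\partial}X\xra{\partial}\cdots$$
is totally acyclic over $S$. Thus $M$ is totally reflexive.

\textbf{Step 3.} The module $X$ is also free over $R$. Hence, for each $i\geq1$, the module $\ext^i_R(M,R)$ is the homology of $\Hom_R(\partial,R)$ on $\Hom_R(X,R)$. We show that this homology is nonzero.

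The ring $R$ acts through the second copy of $E$. Decomposing the first copy as in Construction~\ref{ring}, we find that $(X,\partial)$ has, over $R$, the direct summand
$$\bigl(H\otimes E\otimes V,\ \ x(g_0+\sigma g_1)+\alpha'g_2\bigr).$$
Its $R$-dual is
$$\bigl(H^\vee\otimes E\otimes V^\vee,\ \ x(g_0+\sigma^\vee g_1)+\alpha g_2\bigr).$$
Now decompose the remaining copy of $E$ with respect to $\alpha$. Over $\Lambda$, the dual has the direct summand $\Lambda\otimes H^\vee\otimes H\otimes V^\vee$ with differential $x\otimes\Theta'$, where
$$\Theta'=g_0+\sigma^\vee g_1+\sigma g_2\qquad\text{and}\qquad(\Theta')^2=-1+\lambda(\sigma^\vee)^2+(1-\lambda)\sigma^2.$$
The permutation operators $\sigma^\vee$ and $\sigma$ fix nonzero vectors $\xi\in H^\vee$ and $\eta\in H$. Then $(\Theta')^2$ vanishes on $\xi\otimes\eta\otimes V^\vee$. By Remark~\ref{count}, this summand has nonzero homology.
\end{proof}

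\begin{para}\label{proofB}
\emph{Proof of Theorem~\ref{thmB}.}
Keep the notation of Construction~\ref{module}, and set
$$R_c=R\otimes\Lambda^{\otimes(c-4)},\qquad S_d=S\otimes\Lambda^{\otimes(d-7)},\qquad M_d=S_d\otimes_SM.$$
The rings $R_c$ and $S_d$ have codepths $c$ and $d$. As $d-7\geq c-4$, the map $\vf$ and the inclusion of the first $c-4$ tensor factors make $S_d$ a finite free $R_c$-algebra.

By Proposition~\ref{example} and flatness, $M_d$ is totally reflexive over $S_d$. Hence so is the trivial extension $T=S_d\ltimes M_d$, and the inclusion $\psi\colon S_d\to T$ has finite Gorenstein dimension.

As an $R_c$-module, $T$ has $R_c\otimes_RM$ as a direct summand. For all $i\geq1$ we have
$$\ext^i_{R_c}(R_c\otimes_RM,R_c)\cong R_c\otimes_R\ext^i_R(M,R)\neq0.$$
Thus $\gdim_{R_c}(T)=\infty$, and the composition $R_c\to T$ has infinite Gorenstein dimension by~\ref{cohen}. For $(c,d)=(4,7)$ the first two rings are $R$ and $S$, of lengths $8$ and $32$.\qed
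\end{para}

Over the same ring $R$, the bound on the source remains optimal even if $\psi$ is required to be quasi-complete intersection in the sense of~\cite{AHS}.

\begin{ex}
Make $E$ a module over $R[w]/(w^2)$ by letting $w$ act as $\alpha'$. The ring $S'=R[w]/(w^2)\ltimes E$ is free of rank $5$ over $R$. Consider the complex
$$F=\quad\cdots\xra{x+w}S'\xra{x-w}S'\xra{x+w}S'\xra{x-w}\cdots.$$
By~\eqref{split}, the $\Lambda[w]/(w^2)$-module $S'$ is the direct sum of a free module and $\Lambda\otimes H_{\alpha'}$. On the four-dimensional algebra $\Lambda[w]/(w^2)$, both maps $x\pm w$ have rank $2$. On $\Lambda\otimes H_{\alpha'}$ they act as $x\otimes(1\pm\beta_{\alpha'})$, and $1\pm\beta_{\alpha'}$ is bijective. So $F$ is acyclic. It is totally acyclic, because its dual is isomorphic to a shift of $F$. In other words, $x+w$ is an exact zerodivisor, and $S'\to T'=S'/(x+w)$ is a quasi-complete intersection homomorphism of finite Gorenstein dimension.

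On the other hand, $\Hom_R(F,R)$ has a direct summand with terms $E$ and maps $x\pm\alpha$. Over $\Lambda$, this in turn has a direct summand with terms $\Lambda\otimes H$ and maps $x\otimes(1\pm\sigma)$. Since $1-\sigma$ is not bijective, Remark~\ref{count} gives $\ext^i_R(T',R)\neq0$ for all $i\geq1$. Hence $R\to T'$ has infinite Gorenstein dimension.
\end{ex}

\begin{disc}\label{general}
Consider now all local homomorphisms of finite Gorenstein dimension from a ring of codepth $c$ to a ring of codepth $d$.

They are composable when $c\leq3$, by Theorem~\ref{thmA}. They are also composable when $d\leq3$. Indeed, pass to a surjection $R'\to S'$ as in Step 1 of the proof of Theorem~\ref{compose}. By~\cite{NS}, every semidualizing complex over a ring of codepth at most $3$ is a shift of the ring or is dualizing. Apply this to $S'\lotimes_{R'}D^{R'}$, and use~\ref{auslander} and~\eqref{restrict}.

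Composability can fail whenever $c\geq4$ and $d\geq7$. In the notation of~\ref{proofB}, the projection $R_c\to R$ satisfies $\rhom_{R_c}(R,R_c)\simeq R$, because $\Lambda^{\otimes(c-4)}$ is artinian and Gorenstein. The $R$-module $S_d$ is free, while $T$ has $M$ as an $R$-direct summand. By Remark~\ref{qgor}, the map $R_c\to R\to S_d$ has finite Gorenstein dimension and its composition with $\psi$ does not. Taking $c=d=7$ shows that finite flat dimension is needed in Theorem~\ref{thmA}(b).
\end{disc}

This leaves one range undecided.

\begin{question}\label{open}
Let $\vf\colon R\to S$ have finite Gorenstein dimension and infinite flat dimension. If $\codepth(R)\geq4$ and $4\leq\codepth(S)\leq6$, must $\vf$ be composable?
\end{question}

\end{document}
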